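# The Grothendieck Conjecture for non-archimedean fields of dimension at least two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a complete valued field of rank one and of mixed characteristic, with arbitrary value group and residue field. We measure its dimension by means of Kähler differentials. In dimension $\geqslant 2$ we prove that $K$ is functorially determined by its absolute Galois group, and that every embedding of this group into the Galois group of an arbitrary field comes from a unique place. No ramification filtration is used. In dimension $\leqslant 1$ we prove that $K$ has an extension of finite different whose absolute Galois group is a free pro-$p$-group.

## 0. Introduction

A finite extension of $\mathbb Q_p$ is not determined by its absolute Galois group [JR]. The local analogue of the Grothendieck Conjecture corrects this by adding the ramification filtration. It was proved by Mochizuki [Mo1] in characteristic $0$ and by Abrashkin [Ab1] in characteristic $p$. In [Ab2] Abrashkin obtained it for higher dimensional local fields of mixed characteristic, for $p\geqslant 3$ and for isomorphisms which respect both the filtration and a certain topology on abelian quotients. Later work treats other residue fields [MT], [Mu2], solvable quotients [Hye] and invariants of higher local fields [Mu1]. All these results concern discrete valuations. Where they prove that an isomorphism of groups is geometric, they assume that it preserves an additional structure.

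Function fields behave differently. According to Bogomolov's programme, cf. [BT], [Po] and the recent preprint [OA1], a function field over an algebraically closed field is determined by its Galois group as soon as its dimension is at least two. We show that non-archimedean fields have the same threshold.

Let $K$ be complete for a valuation of rank one, of characteristic $0$ and residue characteristic $p$. We define $\dim K$ as the dimension of the rational Tate module of $\Omega_{O_{\bar K}/O_K}$ over the completion of $\bar K$. It is $0$ for perfectoid fields, $1$ for finite extensions of $\mathbb Q_p$, and $N$ for the $N$-dimensional fields of [Ab2], cf. [GR], [Fo], [Hyo]. Our main result (Theorems 2 and 3) is the following.

*If $\dim K\geqslant 2$, then every continuous embedding of $\Gamma_K$ into the absolute Galois group of an arbitrary field is induced by a unique place. Every isomorphism $\Gamma_K\simeq\Gamma_{K'}$, where $K'$ is complete of rank one and of positive residue characteristic, is induced by a unique field isomorphism.*

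The assumption holds whenever $\operatorname{cd}_p\Gamma_K\geqslant 3$. It also holds for the completed residue fields of Abhyankar points on varieties of dimension $\geqslant 2$ over any complete base of mixed characteristic. An example is the completion of $\mathbb C_p(x,y)$ for the Gauss norm, where there is neither a uniformiser nor a non-trivial cyclotomic character. The result is valid for maximal pro-$p$ quotients when $K$ contains the $p$-th roots of unity. If $K$ contains all $p$-power roots of unity, then the pro-$p$ quotient of nilpotent class 2 already determines $K$ (Theorem 4). This is a non-archimedean form of Bogomolov's conjecture.

The dimension does not change in algebraic extensions of finite different, for example in tame ones. So in dimension $\geqslant2$ the wild inertia group by itself determines the completed maximal tame extension. In dimension $\leqslant 1$ some extension of finite different has a free pro-$p$ Galois group (Theorem 1). Therefore the condition $\dim K\geqslant 2$ is necessary and sufficient for our result to hold for all extensions of finite different. We do not decide which individual fields of dimension $\leqslant 1$ are determined by their Galois groups.

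The proof starts from the identity $x\,d\log x+(1-x)\,d\log(1-x)=0$. It recovers $x$ from the ratio of two proportional differentials, and proportionality is detected by the cup product. One of the two available directions may be the arithmetic one, which appears at any finite level only as torsion. For this reason we work in an ultraproduct of finite extensions and descend afterwards.

Several ideas are borrowed. Differentials of Kummer classes were used in anabelian geometry by Mochizuki [Mo2], and derivations are applied to Milnor $K$-theory in characteristic $p$ in [OA2]. The use of projective geometry is due to Bogomolov and Tschinkel [BT], cf. also [BRT]. Our Proposition 2.1 is a form of the principle that maps preserving collinearity come from places, cf. [CV], and its degenerate alternative is a rigidity condition in the sense of [Wa].

The paper is organised as follows. Section 1 introduces the dimension and the logarithmic derivative. Section 2 constructs places from the Steinberg relation. Section 3 treats fields of dimension $\leqslant 1$. In Section 4 we attach to an isomorphism of Galois groups a place with values in an ultrapower, and in Section 5 we descend it. Section 6 deduces the Grothendieck Conjecture and its variants.

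## 1. Preliminaries

### 1.1. Notation

A non-archimedean field is a field complete for a non-trivial valuation of rank one. Throughout, $K$ is such a field of characteristic $0$ and residue characteristic $p$, and $C$ is the completion of $\bar K$. The valuation $v$ is normalised by $v(p)=1$. For $K\subset L\subset\bar K$ we denote by $O_L$, $m_L$ and $\Gamma_L$ the valuation ring, its maximal ideal and the absolute Galois group. Put $O=O_{\bar K}$. Fix a compatible system $\varepsilon=(\varepsilon_n)_{n\geqslant0}$ of primitive $p^n$-th roots of unity. For any field $F$ put $\widehat{F^*}=\varprojlim F^*/F^{*p^n}$.

We use Ax's Lemma [Ax]: if $L/K$ is finite and $x\in\bar K$, then some $c\in L$ satisfies
$$v(x-c)\geqslant\min_{\sigma\in\Gamma_L}v(\sigma x-x)-p/(p-1)^2.$$
In particular, $C^{\Gamma_L}=L$.

### 1.2. Differentials

For $K\subset L\subset M\subset\bar K$ set $\Omega_{M/L}=O\otimes_{O_M}\Omega_{O_M/O_L}$. This is a torsion module. We need two known facts.

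**(D1)** *The sequence $0\to\Omega_{M/L}\to\Omega_{\bar K/L}\to\Omega_{\bar K/M}\to0$ is exact.*

**(D2)** *The correspondence $p^{-n}\mapsto d\log\varepsilon_n$ identifies $\bar K/(\varepsilon_1-1)^{-1}O$ with the torsion submodule of $\Omega_{O/\mathbb Z_p}$.*

Indeed, for a separable extension of valued fields of rank one, the cotangent complex of the valuation rings has $H_1=0$, cf. [GR, Ch. 6] and [Te, Theorem 5.2.3]. This gives (D1). For $\bar{\mathbb Q}_p$ the statement (D2) is Fontaine's theorem [Fo]. The general case follows from the same vanishing, because $\Omega_{O/\bar{\mathbb Z}_p}$ is torsion-free [GR, Theorem 6.5.20]; cf. also [He, §3].

Let $\mathfrak d(M/L)$ be the infimum of the valuations of the elements of $O$ which kill $\Omega_{M/L}$. We say that $M/L$ has *finite different* if $\mathfrak d(M/L)<\infty$. By (D1), $\mathfrak d$ is subadditive in towers and equals the supremum of its values on finite subextensions.

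A finite extension $M=L(x)$, $x\in O_M$, has finite different, since $p^cO_M\subset O_L[x]$ for some $c$. Any tame extension has $\mathfrak d\leqslant1$. To see this, pass to the maximal unramified extension $L$, whose valuation ring is ind-étale. The valuation ring of a finite tame extension of $L$ is generated by elements $y$ with $y^m\in L$, $p\nmid m$ and $0\leqslant v(y^m)\leqslant 1$. They satisfy $y^{m-1}dy=0$.

### 1.3. The dimension

Let $V$ be the module of sequences $(\xi_n)_{n\geqslant 0}$ in $\Omega_{\bar K/K}$ such that $p\xi_{n+1}=\xi_n$. It is a $C$-vector space with a semilinear action of $\Gamma_K$.

**Definition.** $\dim K=\dim_CV$. The value $\infty$ is allowed.

Suppose $L/K$ has finite different. Then $V$ does not change if $\Omega_{\bar K/K}$ is replaced by $\Omega_{\bar K/L}$. The latter module is $p$-divisible, so $\xi\mapsto\xi_0$ maps $V$ onto it. The kernel $T_L$ is a $p$-adically complete $O_C$-module with $T_L[1/p]=V$, and $\xi\mapsto\xi_1$ identifies $T_L/p$ with the $p$-torsion of $\Omega_{\bar K/L}$. The function
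$$w_L(\xi)=\sup\{v(a)\mid a\in C^*,\ \xi\in aT_L\}$$
makes $V$ a Banach space. If $M/L$ also has finite different, then $T_M/T_L=\Omega_{M/L}$.

The completion $\widehat L$ has the same dimension as $K$. Indeed, $\widehat L\otimes_L\bar K$ is an algebraic closure of $\widehat L$. Its valuation ring is $O_{\widehat L}\otimes_{O_L}O$, because this subring is $p$-torsion-free and its reduction $O/p$ embeds into the reduction of the valuation ring. This base change does not alter the torsion module $\Omega_{\bar K/L}$.

### 1.4. The logarithmic derivative

For a non-zero $x\in O$ choose roots $x_n$ with $x_0=x$ and $x_{n+1}^p=x_n$. Put
$$Dx=(x_n^{p^n-1}dx_n)_{n\geqslant0}\in V,\qquad\partial x=x^{-1}Dx.$$
By the Leibniz rule, $\partial$ extends to a homomorphism on the group of all such sequences in $\bar K^*$. In particular, $\partial\varepsilon=(d\log\varepsilon_n)$. Another choice of roots changes $\partial x$ by an element of $\mathbb Z_p\partial\varepsilon$.

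**Lemma 1.1.** *Suppose $L/K$ has finite different.*

a) *If $x\in L^*$ and $0\ne\pi\in m_L$, then $\pi\partial x\in T_L$.*

b) *If $x\in O\setminus\{0,1\}$, then $x\partial x+(1-x)\partial(1-x)\in p^{-1}O_C\,\partial\varepsilon$.*

c) *If $\varepsilon_{n+1}\in L$, then $\partial\varepsilon\in p^{n+1}T_L$.*

d) *If $\dim K\geqslant2$ and $\varepsilon_2\in L$, then there are $u_1,u_2\in O_L^*$ such that for all $c_1,c_2\in C$,*
$$w_L(c_1\partial u_1+c_2\partial u_2)\leqslant\min\{v(c_1),v(c_2)\}+2.$$

*Proof.* a) We have $Dx\in T_L$ for $x\in O_L$, and $L^*$ is generated by the elements $x$ with $0\leqslant v(x)\leqslant v(\pi)$.

b) Compute the sequence $Dx+D(1-x)$ in $\Omega_{O/\mathbb Z_p}$. Its initial term is zero, so it lies in the Tate module of $\Omega_{O/\mathbb Z_p}$. By (D2) this is $(\varepsilon_1-1)^{-1}O_C\cdot(d\log\varepsilon_n)$.

c) The sequence $\varepsilon$ is the $p^{n+1}$-th power of a sequence which starts with $\varepsilon_{n+1}\in O_L^*$.

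d) Lift a $p$-torsion element of $\Omega_{\bar K/L}$ to $\xi\in\Omega_{O/\mathbb Z_p}$. Then $p\xi=\sum a_j\,du_j$ with $a_j\in O$ and $u_j\in O_L^*$. The difference $\xi-\sum a_j(Du_j)_1$ is killed by $p$. By (D2) it is a multiple of $d\log\varepsilon_2$, so it vanishes in $\Omega_{\bar K/L}$. Thus the elements $\partial u$, $u\in O_L^*$, generate $T_L/p$.

If $V_0$ is a proper closed subspace of $V$, then $T_L\not\subset V_0+pT_L$, as one sees by iteration. Hence $\partial u\notin V_0+pT_L$ for some unit $u$. Apply this to $V_0=0$ and then to $V_0=C\partial u_1$. We obtain $w_L(\partial u_1)\leqslant1$ and $w_L(\partial u_2-c\partial u_1)\leqslant1$ for all $c\in C$. Since $\partial u_2\in T_L$, these inequalities imply d). The lemma is proved.

Put $\bar V=V/C\partial\varepsilon$. Then $\partial$ induces a homomorphism $\bar\partial:\bar K^*\to\bar V$. By b), applied to $x$ or to $x^{-1}$,
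$$\bar\partial(1-x)=\frac{x}{x-1}\,\bar\partial x\qquad(x\ne0,1).\tag{1}$$
If $L/K$ is finite, then $\bar\partial$ is bounded on $L^*$ and extends by continuity to $\widehat{L^*}$.

### 1.5. Symbols

Call a field *$p$-closed* if it has no cyclic extension of degree $p$ and, in characteristic $\ne p$, contains the $p$-th roots of unity. Let $\widetilde F/F$ be a Galois extension with group $H$, where $\widetilde F$ is $p$-closed of characteristic $\neq p$. Then $H^1(H,\mu_{p^n})=F^*/F^{*p^n}$, and $H^2(H,\mu_{p^n}^{\otimes2})$ embeds into $H^2(F,\mu_{p^n}^{\otimes2})$. The last group is $K_2(F)/p^n$ by the Merkurjev–Suslin theorem [MS].

So $\{x,y\}\in p^nK_2(F)$ if and only if the cup product of $x$ and $y$ vanishes in $H^2(H,\mu_{p^n}^{\otimes2})$. If $\mu_{p^n}\subset F$, this means that the cyclic algebra $(x,y)$ of degree $p^n$ splits. That is a first order condition, and therefore it passes to ultraproducts.

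## 2. Steinberg homomorphisms and places

### 2.1. Construction of a place

Let $F$ be a field, and let $W$ be a vector space over a field $E$ of characteristic $0$.

**Definition.** A homomorphism $\omega:F^*\to W$ is *$E$-Steinberg* if $\omega(x)$ and $\omega(1-x)$ are linearly dependent over $E$ for all $x\ne0,1$. It is *degenerate* if there is a subspace $\ell$ of dimension $\leqslant1$ such that $\omega(1-x)\in\{0,\omega(x)\}$ whenever $\omega(x)\notin\ell$.

In the degenerate case the induced map $F^*\to W/\ell$ is $\mathbb Q$-Steinberg.

**Proposition 2.1.** *If $\omega$ is $E$-Steinberg and non-degenerate, then there is a unique place $\iota:F\to E\cup\{\infty\}$ such that*
$$\omega(1-x)=\frac{\iota(x)}{\iota(x)-1}\,\omega(x)\quad\text{whenever }\omega(x)\ne0.\tag{2}$$
*Here $\iota(x)\neq1$ for such $x$, and the fraction equals $1$ if $\iota(x)=\infty$.*

*Proof.* We have $\omega(-1)=0$. Hence $\omega(a)$, $\omega(b)$ and $\omega(a+b)$ lie on an affine line whenever they are defined. If $\omega(x)\ne0$, define $j(x)\in E\cup\{\infty\}$, $j(x)\neq-1$, by
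$$\omega(1+x)=\frac{j(x)}{1+j(x)}\,\omega(x).$$
If $\omega(a)\ne\omega(b)$, then $\omega(a+b)$ is the barycentre of $\omega(a)$ and $\omega(b)$ with weights $1:j(b/a)$. In particular, $j(x^{-1})=j(x)^{-1}$. Call $t$ *regular* if $\omega(t)\neq0$ and $j(t)\in E^*$. By non-degeneracy there are regular $t_1,t_2$ with independent images.

2.1.1. *Suppose $\omega(x)$ and $\omega(t)$ are independent. Then $j(x/t)=j(x)/j(t)$ whenever the right side is defined. If $t$ is regular, then also $j((1+x)/t)=(1+j(x))/j(t)$.*

Write $j(x)=\beta/\alpha$ and $j(t)=\beta'/\alpha'$. Use homogeneous barycentric coordinates $(X_0:X_1:X_2)$ with respect to the points $0,\omega(x),\omega(t)$. Then $\omega(1+x)=(\alpha:\beta:0)$ and $\omega(1+t)=(\alpha':0:\beta')$.

Independence gives $1+x+t\ne0$. The point $Z=\omega(1+x+t)$ lies on the lines $\beta X_0=\alpha X_1$ and $\beta'X_0=\alpha'X_2$. Therefore
$$Z=(\alpha\alpha':\beta\alpha':\alpha\beta'),$$
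and the last two coordinates are not both zero. The point $\omega(x+t)$ is collinear with $0$ and $Z$, and it lies on the line $X_0=0$. So it equals $(0:\beta\alpha':\alpha\beta')$, which is the first formula. For regular $t$, the point $Z$ is the barycentre of $\omega(t)$ and $\omega(1+x)$ with weights $\alpha\beta':(\alpha+\beta)\alpha'$. This is the second formula.

2.1.2. Put $\iota(0)=0$, and put $\iota(x)=j(x)$ if $\omega(x)\ne0$. If $\omega(x)=0$, put $\iota(x)=j(x/t)j(t)$ with a regular $t$. For regular $s,t$ with independent images we have
$$j(x/t)/j(s)=j(x/ts)=j(x/s)/j(t),$$
so the choice of $t$ is irrelevant. Clearly $\iota(1)=1$ and $\iota(x^{-1})=\iota(x)^{-1}$.

We claim that $\iota(x/t)=\iota(x)/\iota(t)$ for all $x\in F^*$ and all regular $t$. This is already known unless $\omega(x)$ is a non-zero multiple of $\omega(t)$. In that case take a regular $s$ with $\omega(s)\notin E\omega(t)$. Then $ts$ is regular, and the known cases give
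$$\iota(x/t)/\iota(s)=\iota(x/ts)=\iota(x)/(\iota(t)\iota(s)).$$

For any $x,y\in F^*$, the images of $xt_1^m$ and $yt_2^m$ are independent for a suitable integer $m$. So the claim and n.2.1.1 give $\iota(xy)=\iota(x)\iota(y)$ whenever the right side is defined.

2.1.3. It remains to show that $\iota(1+x)=1+\iota(x)$. For $\omega(x)\ne0$ this follows from the second formula of n.2.1.1.

Suppose $\omega(x)=0$ and $\iota(x)\ne\infty$. Take a regular $t$, with $\omega(t)\ne\omega(1+x)$ if $x\ne-1$. Then $\omega(t+x)=\omega(t)/(1+j(x/t))\ne0$. The case already treated gives
$$\iota(t)+\iota(1+x)=\iota(1+t+x)=1+\iota(t+x)=1+\iota(t)+\iota(x).$$
The case $\iota(x)=\infty$ follows by passing to $x^{-1}$.

Thus $\iota$ is a place, and it satisfies (2). The relation (2) determines $\iota$ outside $\operatorname{Ker}\omega$, and multiplication by a regular element then determines it everywhere. The proposition is proved.

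### 2.2. Vanishing symbols

Let $B\supset\mathbb Q_p$ be a non-archimedean field with valuation $v$ and valuation ring $R$.

**Lemma 2.2.** *Let $T$ be a torsion-free $R$-module and let $\delta:F^*\to T/p^n$ be a homomorphism. Suppose that for each $x\ne0,1$ one of $\delta(x),\delta(1-x)$ is an $R$-multiple of the other. If $\{a,b\}\in p^nK_2(F)$, then one of $\delta(a),\delta(b)$ is an $R$-multiple of the other modulo $p^{[n/2]}$.*

*Proof.* The map $\delta\wedge\delta$ factors through $K_2(F)/p^n$. Let $\xi,\xi'\in T$ lift $\delta(a),\delta(b)$. The module $T$ is a filtered union of free modules of finite rank, so $\xi\wedge\xi'\in p^n\bigwedge^2T_0$ for one of them, say $T_0$.

Choose a basis of $T_0$. By symmetry we may assume that $\xi_1\neq 0$ has the least valuation among all coordinates of $\xi$ and $\xi'$. Put $c=\xi'_1/\xi_1\in R$. Each coordinate of $\xi'-c\xi$ has valuation at least $\max\{v(\xi_1),n-v(\xi_1)\}\geqslant n/2$. The lemma is proved.

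**Corollary 2.3.** *Let $\omega$ be a bounded $B$-Steinberg homomorphism from $F^*$ to a normed $B$-space. Suppose $\{x_n,y_n\}\in p^nK_2(F)$ for all $n$, $\omega(x_n)\to\xi$ and $\omega(y_n)\to\xi'$. Then $\xi$ and $\xi'$ are linearly dependent over $B$.*

*Proof.* Apply the lemma to a ball $T$ containing the image of $\omega$. If $\xi,\xi'$ were independent, their combinations with coefficients in $R$, one of them equal to $1$, would be bounded away from zero, because $B$ is complete.

## 3. Fields of dimension at most one

Call $L\subset\bar K$ *admissible* if $L/K$ has finite different and $\Gamma_L$ is a pro-$p$-group. The fixed field $L_0$ of a Sylow $p$-subgroup of $\Gamma_K$ is admissible, because it is tame over $K$. An admissible field $L$ contains $\varepsilon_1$, has a dense value group, and splits all polynomials of degree $<p$. By Lemma 1.1 a), $w_L(\partial x)\geqslant0$ for $x\in L^*$.

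For $s>0$ put $U_L(s)=\{x\in L\mid v(x-1)\geqslant s\}$, and put $e=p/(p-1)$. If $s>e$, then $U_L(s)\subset L^{*p}$. For non-zero $x,y\in m_L$, the Steinberg relations for $x$ and $x(1-y)$ give
$$\{1-x,1-y\}=-\Big\{1+\frac{xy}{1-x},\ x(1-y)\Big\}.\tag{3}$$
In particular, $\{U_L(s),U_L(t)\}\subset pK_2(L)$ if $s+t>e$.

### 3.1. Extensions of degree $p$

Let $L$ be admissible, $a\in L^*\setminus L^{*p}$, $y^p=a$ and $M=L(y)$. Let $\sigma$ generate $\operatorname{Gal}(M/L)$. Put
$$\mu=\sup_{c\in L}v(y-c)-v(y),\qquad b=\frac1{p-1}-\mu.$$
The extension may have defect, so the supremum need not be attained. Differentials of such extensions are computed in [CK]; we prove the estimates which we need.

**Lemma 3.1.** a) *$0\leqslant b\leqslant 1/(p-1)$, and $v(\sigma x-x)\geqslant v(x)+b$ for all $x\in M$.*

b) *$b\leqslant\mathfrak d(M/L)\leqslant(p-1)b$.*

c) *If $0<s<p\mu$, then $a\in L^{*p}U_L(s)$. If $a\in U_L(s)$, then $p\mu\geqslant s$.*

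d) *If $w_L(\partial a)\geqslant\gamma$, where $0<\gamma\leqslant1$, then $\mu\geqslant\gamma/4p$.*

*Proof.* For $c\in L$ the quotient $\sigma(y-c)/(y-c)$ is a unit, and its difference from $1$ has valuation $1/(p-1)+v(y)-v(y-c)$. The elements $y-c$ and $L^*$ generate $M^*$. This gives a). Part c) follows from the factorisation $a/c^p-1=\prod_{\zeta^p=1}(y/c-\zeta)$.

Suppose $z\in M\setminus L$ and $v(z-c)\leqslant v(z)+\eta$ for all $c\in L$. Factoring polynomials into linear factors, we obtain for $a_j\in L$
$$v\Big(\sum_{j<p}a_jz^j\Big)\leqslant\min_j v(a_jz^j)+p\eta.\tag{4}$$

b) Given $\eta>0$, choose $z=(y-c)/c'$ with $c,c'\in L$, $v(y-c)\geqslant v(y)+\mu-\eta$ and $0\leqslant v(z)\leqslant\eta$. Then $v(\sigma z-z)\leqslant b+2\eta$. By (4), the elements of $L$ of valuation $\geqslant2p\eta$ multiply $O_M$ into $O_L[z]$. Also, $dz$ is killed by $\prod_{0<j<p}(\sigma^jz-z)$. Letting $\eta\to0$ we obtain the upper bound. By a), $\sigma-1$ is an $O_L$-derivation from $O_M$ to $O_M/\{v\geqslant2b\}$. Its values on these elements $z$ give the lower bound.

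d) Suppose $\mu<\gamma/4p$. Multiplication of $a$ by a $p$-th power preserves the assumptions, so we may take $0\leqslant v(y)\leqslant\gamma/4$. By (4), the map
$$\sum_{j<p}a_jy^j\longmapsto\sum_{j<p}ja_jy^j$$
is an $O_L$-derivation from $O_M$ to $M/\{v\geqslant1-\gamma/2\}$. On the other hand, $dy$ is a unit multiple of the image of $p^{-1}y\,\partial a$ in $V/T_L$. By (D1), every $c\in O_L$ with $v(c)>1-\gamma$ kills $dy$ in $\Omega_{O_M/O_L}$. Applying the derivation we obtain $1-\gamma+\gamma/4\geqslant1-\gamma/2$, which is false. The lemma is proved.

### 3.2. Norms and symbols

Until the end of this section we assume that $\dim K\leqslant1$.

**Lemma 3.2.** *If $L\subset M$ are admissible and $\mathfrak d(M/L)>0$, then $L^*\subset M^{*p}U_M(\gamma)$ for some $\gamma>0$.*

*Proof.* Here $V$ is a line, so $w_M-w_L$ is constant on $V\setminus\{0\}$. This constant is at least $\mathfrak d(M/L)$. Hence $w_M(\partial a)\geqslant\mathfrak d(M/L)$ for all $a\in L^*$. It remains to apply Lemma 3.1 d) and c) over $M$.

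**Lemma 3.3.** *In the notation of n.3.1, if $0<\eta<pb$, then $L^*=N_{M/L}(M^*)\,U_L(pb-\eta)$.*

*Proof.* By Lemma 3.1 b), Lemma 3.2 applies to $M/L$, and we may take $\gamma\leqslant b$. By Lemma 3.1 a), $N(c)/c^p\in U_M(b)$ for $c\in M^*$. So for each $z\in L^*$ there is a $c\in M^*$ with $z/N(c)\in U_L(\gamma)$.

It remains to improve an element $1+z$ with $0<s=v(z)\leqslant pb-\eta$. Take $c$ for this $z$, so that $v(c)=s/p$. Then
$$N(1+c)=1+N(c)+\operatorname{Tr}(c'),\qquad v(c')\geqslant s/p.$$
Since $\operatorname{Tr}\equiv(\sigma-1)^{p-1}\bmod p\mathbb Z[\sigma]$, we have
$$v(\operatorname{Tr}c')\geqslant s/p+(p-1)b\geqslant s+\eta/2.$$
Thus $(1+z)/N(1+c)\in U_L(s+\min\{\gamma,\eta/2\})$. Finitely many such steps prove the lemma.

**Proposition 3.4.** *If $L$ is admissible and $0<\eta<e$, then each symbol in $K_2(L)/p$ can be written as $\{z,z'\}$ with $z\in U_L(e-\eta)$.*

*Proof.* Consider $\{a,a'\}$ with $a\notin L^{*p}$, and take $\eta$ small. If $\mu>0$, we may assume $a\in U_L(p\mu-\eta/2)$ by Lemma 3.1 c). If $b>0$, we may assume $a'\in U_L(pb-\eta/2)$ by Lemma 3.3. Since $p\mu+pb=e$, we are done if $\mu$ or $b$ is zero. Otherwise apply (3).

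**Theorem 1.** *Suppose $\dim K\leqslant1$, and let $k$ be the residue field of $K$. Then*

a) *$\operatorname{cd}_p\Gamma_K\leqslant2$;*

b) *$[v(K^*):pv(K^*)]\cdot[k:k^p]\leqslant p$;*

c) *there is an extension $L/K$ of finite different such that $\Gamma_L$ is a free pro-$p$-group, possibly trivial.*

*Proof.* a) Work over $L=L_0$. By Proposition 3.4 and (3), a symbol in $K_3^M(L)/p$ vanishes if one of its entries lies in $L^{*p}(1+m_L)$. If the first entry does not lie there, then it has $\mu=0$. By Lemma 3.3 the second entry can then be moved into $1+m_L$. So $K^M_3(L)/p=0$. By the norm residue theorem [Vo] this group is $H^3(\Gamma_L,\mathbb Z/p)$, and a) follows.

b) The product does not change on passing to $L=L_0$. Suppose it exceeds $p$. Choose two members $a,a'$ of a family which consists of elements with values independent modulo $p$ and of units with $p$-independent residues. Then $M=L(a^{1/p})$ has $\mu=0$, so $\mathfrak d(M/L)>0$. But $a'\notin M^{*p}(1+m_M)$. This contradicts Lemma 3.2.

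c) For $j\geqslant1$ use Zorn's Lemma to choose an extension $L_j$ of $L_{j-1}$ which is maximal subject to $\mathfrak d(L_j/L_{j-1})\leqslant2^{-j}$. The union $L$ is admissible. We show that every symbol in $K_2(L_{j-1})/p$ vanishes over $L_j$. Write it as $\{z,z'\}$ with $z\in U_{L_{j-1}}(e-\eta)$.

If $\mathfrak d(L_j/L_{j-1})>0$, take $\eta$ smaller than the number $\gamma$ from Lemma 3.2 and apply (3) over $L_j$. If $\mathfrak d(L_j/L_{j-1})=0$, take $\eta<2^{-j}$. Lemma 3.1 b), c) gives $\mathfrak d(L_j(z^{1/p})/L_j)\leqslant\eta$. By maximality, $z\in L_j^{*p}$.

Hence $H^2(\Gamma_L,\mathbb Z/p)=K_2(L)/p=0$, and $\Gamma_L$ is free. The theorem is proved.

## 4. A place with values in an ultrapower

4.1. In Sections 4 and 5 we assume that $\dim K\geqslant2$. Let $\widetilde K/K$ and $\widetilde F/F$ be Galois extensions, where $\widetilde K\subset\bar K$ and $\widetilde F$ are $p$-closed and $F$ is an arbitrary field. Suppose that both Galois groups are identified with one profinite group $G$. For an open subgroup $H\subset G$, denote the fixed fields by $K_H$ and $F_H$.

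**Lemma 4.1.** *Suppose $L/K$ is finite, $\varepsilon_{n+1}\in L$ and $\{a,b\}\in p^nK_2(L)$. Then one of $p\partial a$, $p\partial b$ is an $O_C$-multiple of the other modulo $p^{[n/2]}T_L$.*

*Proof.* By Lemma 1.1, $p\partial$ induces a homomorphism $L^*\to T_L/p^n$ which kills $-1$. We check the assumption of Lemma 2.2. For $x\in O_L$ it follows from Lemma 1.1 b), c), because $x$ or $1-x$ is a unit. For $x\notin O_L$ use $1-x=-x(1-x^{-1})$. The lemma is proved.

It follows that $\operatorname{char}F\ne p$. Otherwise Artin–Schreier theory would give $H^2(H,\mathbb Z/p^n)=0$ for all open $H$ and all $n$. Take $L=K_H$ containing $\varepsilon_{n+1}$. By n.1.5 the units from Lemma 1.1 d) would satisfy $\{u_1,u_2\}\in p^nK_2(L)$. For large $n$ this contradicts Lemma 4.1.

### 4.2. Ultraproducts

Let $I$ be the directed set of pairs $i=(H,n)$ such that $H$ is open and normal in $G$, and both $K_i=K_H$ and $F_i=F_H$ contain the $p^{n+1}$-th roots of unity. Write $n=n_i$. Choose an ultrafilter on $I$ which contains all the sets $\{i\mid i\geqslant i_0\}$. Limits and the words "almost all" refer to this ultrafilter. We introduce the following objects.

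a) $\mathbb K$ and $\mathbb F$ are the ultraproducts of the fields $K_i$ and $F_i$. They contain $\widetilde K$ and $\widetilde F$, respectively.

b) $E$ is the ring of bounded families $(c_i)$ in $C$ modulo those with $v(c_i)\to\infty$. It is a non-archimedean field containing $C$.

c) $W$ is the space of families $(\xi_i)$ in $V$ with $w_{K_i}(\xi_i)$ bounded below, modulo those with $w_{K_i}(\xi_i)\to\infty$. It is a normed $E$-space.

The group $\Gamma_K^I$ acts on all these objects. On $\widetilde F$ and $\widetilde K$ an element $(\sigma_i)$ acts through the image of $\lim\sigma_i$ in $G$.

By Lemma 1.1, the rule $(a_i)\mapsto(\partial a_i)$ defines a bounded homomorphism $\omega_K:\mathbb K^*\to W$. Its value depends only on the classes of the $a_i$ modulo $p^{n_i}$-th powers. It vanishes on the $p$-divisible group $\widetilde K^*$. By Lemma 1.1 d), its image contains two vectors which are independent over $E$.

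Choose a compatible system of $p$-power roots of unity in $\widetilde F$. Together with $\varepsilon$, it gives isomorphisms
$$\theta_i:F_i^*/F_i^{*p^{n}}\simeq H^1(H,\mathbb Z/p^n)\simeq K_i^*/K_i^{*p^n},\qquad i=(H,n).$$
By n.1.5, $\theta_i$ and its inverse preserve the vanishing of symbols modulo $p^{n}$. Define
$$\omega:\mathbb F^*\to W,\qquad\omega((x_i))=\omega_K((\theta_ix_i)).$$

**Proposition 4.2.** *The homomorphism $\omega$ is $E$-Steinberg and non-degenerate.*

*Proof.* The first statement follows from Lemma 4.1, applied to $\theta_i(x_i)$ and $\theta_i(1-x_i)$.

Suppose $\omega$ is degenerate with respect to $\ell$. Then $\bar\omega:\mathbb F^*\to W/\ell$ is a bounded $\mathbb Q_p$-Steinberg homomorphism. By Lemma 1.1 d) there are units $u_i\in K_i$ with $\omega_K((u_i))\notin\ell$. Put $a=(p^{1/p}u_i)$. Then $\omega_K(a)\notin\ell$, and Lemma 1.1 b), c) gives
$$\omega_K(1-a)=c\,\omega_K(a),\qquad c=a/(a-1)\in E.$$

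Choose $x,y\in\mathbb F^*$ which correspond to $a$ and $1-a$ under the maps $\theta_i$. For each $m$ we have $\{x_i,y_i\}\in p^mK_2(F_i)$ for almost all $i$. By n.1.5, $\{x,y\}\in p^mK_2(\mathbb F)$ for all $m$. By Corollary 2.3, the vectors $\bar\omega(x)\ne0$ and $\bar\omega(y)=c\,\bar\omega(x)$ are dependent over $\mathbb Q_p$. So $c\in\mathbb Q_p$, whereas $v(c)=1/p$. The proposition is proved.

**Corollary 4.3.** *There is a $\Gamma_K^I$-equivariant place $\iota:\widetilde F\to E\cup\{\infty\}$.*

*Proof.* Proposition 2.1 gives a place $\iota$ of $\mathbb F$. For $\sigma\in\Gamma_K^I$ we have $\omega(\sigma x)=\psi(\sigma)\,\sigma\omega(x)$, where the scalar $\psi(\sigma)\in\mathbb Z_p^*$ comes from the quotient of the two cyclotomic characters. This scalar cancels in (2). By uniqueness, $\sigma^{-1}\iota\sigma=\iota$. It remains to restrict $\iota$ to $\widetilde F$.

## 5. Descent of the place

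5.1. Let $\iota:\widetilde F\to E\cup\{\infty\}$ be any $\Gamma_K^I$-equivariant place. Take an open subgroup $H$ such that $L=K_H$ contains $\varepsilon_2$. The place $\iota$ identifies the $p$-power roots of unity of $\widetilde F$ and $\widetilde K$ as $G$-modules. So it induces an isomorphism
$$\kappa:\widehat{F_H^*}\longrightarrow\widehat{L^*},$$
which preserves the vanishing of symbols modulo each $p^n$ in both directions. Put $\lambda=\bar\partial\circ\kappa:F_H^*\to\bar V$. This is a bounded homomorphism. By Lemma 1.1 d), $\bar\partial$ does not vanish identically on $L^*$.

**Lemma 5.1.** *Suppose $x\in F_H$ and $\iota(x)\in E^*$. Then $\iota(x)$ is represented by a family $(c_i)$ with $c_i\in L^*$. For every such family, $c_i\to\kappa(x)$ in $\widehat{L^*}$.*

*Proof.* Represent $\iota(x)$ by a family $(c_i)$ in $\bar K$. Since $\iota(x)$ is fixed by the whole group $\Gamma_L^I$, we have $\min_{\sigma\in\Gamma_L}v(\sigma c_i-c_i)\to\infty$. Ax's Lemma gives the first statement.

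Fix $m$ and take $y\in\widetilde F$ with $y^{p^m}=x$. Then $\iota(y)=(d_i)$ for suitable roots $d_i$ with $d_i^{p^m}=c_i$. Compare the cocycles $\sigma d_i/d_i$ and $\iota(\sigma y/y)$ on $\Gamma_L$, both with values in the finite group $\mu_{p^m}$. If they differ for almost all $i$, choose $\sigma_i$ at which they differ. Then equivariance fails for $(\sigma_i)$ and $y$. Hence $c_i\equiv\kappa(x)$ modulo $p^m$-th powers for almost all $i$. The lemma is proved.

**Lemma 5.2.** *If $x\in F_H^*$ and $\lambda(x)\ne0$, then $\iota(x)\in L\cup\{\infty\}$, $\iota(x)\neq1$, and*
$$\lambda(1-x)=\frac{\iota(x)}{\iota(x)-1}\,\lambda(x).\tag{5}$$

*Proof.* By Lemma 5.1, $\iota(z)=1$ implies $\lambda(z)=0$. Applied to $z=x$, this excludes $\iota(x)=1$. Applied to $z=1-x$ and $z=1-x^{-1}$, it settles the cases $\iota(x)=0$ and $\iota(x)=\infty$.

In the remaining case write $\iota(x)=(c_i)$ with $c_i\in L\setminus\{0,1\}$. By Lemma 5.1, $\bar\partial c_i\to\lambda(x)$ and $\bar\partial(1-c_i)\to\lambda(1-x)$. The numbers $r_i=c_i/(c_i-1)$ are bounded for almost all $i$, so (1) gives $r_i\lambda(x)\to\lambda(1-x)$. Since $\lambda(x)\ne0$ and $L$ is complete, the $r_i$ converge in $L$. This proves the lemma.

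**Proposition 5.3.** *The finite values of $\iota$ on $F_H$ form a dense subfield of $L$. The place $\iota$ is unique.*

*Proof.* Let $B$ be the smallest closed subfield of $L$ containing all finite values $\iota(x)$ with $x\in F_H^*$ and $\lambda(x)\ne0$. By (5), $\lambda$ is $B$-Steinberg.

Take $a\in L^*$ with $\bar\partial a\ne0$. Choose $x_n,y_n\in F_H^*$ such that $\kappa(x_n)\equiv a$ and $\kappa(y_n)\equiv1-a$ modulo $p^n$-th powers. Then $\{x_n,y_n\}\in p^nK_2(F_H)$, and
$$\lambda(x_n)\to\bar\partial a,\qquad\lambda(y_n)\to\frac a{a-1}\,\bar\partial a.$$
By Corollary 2.3, $a\in B$. The complement of a proper subgroup generates the whole group $L^*$, so $B=L$.

Since $L\ne\mathbb Q_p$, there is a $t\in F_H^*$ with $\lambda(t)\ne0$ and $\iota(t)\in L^*$. If $\lambda(x)=0$, then $\lambda(xt)\neq0$, and therefore $\iota(x)=\iota(xt)/\iota(t)\in L\cup\{\infty\}$. This proves the first statement.

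On the $p$-power roots of unity, a second equivariant place differs from $\iota$ by an exponent in $\mathbb Z_p^*$. So its homomorphism $\lambda$ is a non-zero multiple of ours. By (5) the two places agree outside $\operatorname{Ker}\lambda$. Multiplication by $t$ shows that they agree on $F_H$. As $H$ can be arbitrarily small, the proposition is proved.

5.2. We can now state the principal result.

**Theorem 2.** *Suppose $\dim K\geqslant2$ and $F$ is an arbitrary field. Let $\widetilde K/K$ and $\widetilde F/F$ be Galois extensions such that $\widetilde K$ and $\widetilde F$ are $p$-closed. Then for any continuous injective homomorphism*
$$\varphi:\operatorname{Gal}(\widetilde K/K)\longrightarrow\operatorname{Gal}(\widetilde F/F)$$
*there is a unique place $\iota:\widetilde F\to\widetilde K\cup\{\infty\}$ such that $\iota(\varphi(\sigma)x)=\sigma\iota(x)$ for all $\sigma$ and $x$. For each open subgroup $H$, the finite values of $\iota$ on the fixed field of $\varphi(H)$ form a dense subfield of $K_H$.*

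*Proof.* Replace $F$ by the fixed field of the image of $\varphi$. Corollary 4.3 and Proposition 5.3 give the existence. A $G$-equivariant place with values in $\widetilde K$ is $\Gamma_K^I$-equivariant, so Proposition 5.3 also gives the uniqueness.

Density is known for small $H$. For a general $H$ take a small open normal subgroup $H'\subset H$. If $x\in F_{H'}$ and $\iota(x)$ is sufficiently close to $a\in K_H$, then the value of $\iota$ on $[H:H']^{-1}\operatorname{Tr}_{F_{H'}/F_H}(x)$ is as close to $a$ as we wish. The theorem is proved.

## 6. The Grothendieck Conjecture for non-archimedean fields

### 6.1. Isomorphisms of Galois groups

**Theorem 3.** *Suppose $\dim K\geqslant2$, and let $K'$ be any non-archimedean field of positive residue characteristic. Let $\widetilde K/K$ and $\widetilde K'/K'$ be Galois extensions such that $\widetilde K$ and $\widetilde K'$ are $p$-closed. Then every isomorphism of profinite groups $\operatorname{Gal}(\widetilde K/K)\simeq\operatorname{Gal}(\widetilde K'/K')$ is induced by a unique field isomorphism $\widetilde K'\simeq\widetilde K$. It maps $K'$ onto $K$ and preserves the valuation rings. In particular, $\operatorname{Out}\Gamma_K=\operatorname{Aut}K$.*

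*Proof.* Let $\iota$ be the place from Theorem 2. Its existence implies $\operatorname{char}K'=0$. Fix a small open subgroup $H$ and put $L=K_H$, $L'=K'_H$. Consider three valuation rings of $L'$: the given ring $O_{L'}$, the ring $R$ of the place $\iota$, and $R_1=\iota^{-1}(O_L)\subset R$.

The elements close to $1$ for $O_{L'}$ are $p$-th powers, by completeness. By Lemma 5.1 the same holds for the elements of $1+p^3R_1$. If $O_{L'}$ and $R_1$ were independent, the approximation theorem would give $L'^*=L'^{*p}$. Then $L^*=L^{*p}$, which is impossible because $\bar\partial$ is bounded and non-zero on $L^*$.

So these valuations are dependent. Since $O_{L'}$ has rank one, $R_1\subset O_{L'}$. Hence $R$ and $O_{L'}$ are comparable. But $R$ contains $\mathbb Q$ and $O_{L'}$ does not. Therefore $R=L'$, that is, $\iota$ is a field embedding. Now $R_1$ has rank one and equals $O_{L'}$. The image of $L'$ is complete and dense in $L$, so it equals $L$. Passing to the union over all $H$, we obtain the theorem.

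**Corollary 6.1.** *The conclusions of Theorems 2 and 3 hold in each of the following cases:*

a) *$\operatorname{cd}_p\Gamma_K\geqslant3$;*

b) *$[v(K^*):pv(K^*)]\cdot[k:k^p]\geqslant p^2$, where $k$ is the residue field.*

*They then also hold for the completion of any tame algebraic extension of $K$.*

This follows from Theorem 1 and nn.1.2–1.3. Case b) includes the completed residue fields of Abhyankar points on varieties of dimension $\geqslant2$ over any non-archimedean field of mixed characteristic. It includes the points of types 2 and 3 on curves over a discretely valued base. It also includes the $N$-dimensional local fields of [Ab2] with $N\geqslant2$. Thus for $N\geqslant 2$ the conclusion of [Ab2, Theorem 6] holds for all $p$ and without either of its assumptions a), b).

### 6.2. Two characterisations

The first statement is an analogue of the Galois characterisation of $p$-adically closed fields, cf. [Ko].

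**Corollary 6.2.** *Suppose $\dim K\geqslant2$. A field $F$ satisfies $\Gamma_F\simeq\Gamma_K$ if and only if it has a henselian valuation, possibly trivial, whose value group is divisible and whose residue field is isomorphic to a dense, relatively algebraically closed subfield of $K$.*

*Proof.* Suppose $\Gamma_F\simeq\Gamma_K$. The valuation of $\bar F$ given by Theorem 2 is $\Gamma_F$-invariant, so its restriction to $F$ is henselian. Its residue field $\bar k\subset\bar K$ is algebraically closed of characteristic $0$, and the residue field of $F$ is $\bar k\cap K$. By density, $\Gamma_F$ acts faithfully on $\bar k$. So the inertia group is trivial and the value group of $F$ is divisible. The converse follows from ramification theory in residue characteristic $0$ and Krasner's Lemma.

**Corollary 6.3.** *The following conditions are equivalent:*

a) *$\dim K\geqslant2$;*

b) *the conclusion of Theorem 2 holds for the completion of every extension $L/K$ of finite different;*

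c) *there is no extension $L/K$ of finite different such that $\Gamma_L$ is a free pro-$p$-group.*

*Proof.* By n.1.3, a) implies b). Every free pro-$p$-group is the absolute Galois group of a field of characteristic $p$ [FJ, Corollary 23.1.2], and such a field has no place with values in characteristic $0$. So b) implies c). Finally, c) implies a) by Theorem 1.

### 6.3. Quotients of nilpotent class 2

Denote by $\Pi_K$ the maximal pro-$p$ quotient of $\Gamma_K$ of nilpotent class $\leqslant 2$.

**Theorem 4.** *Let $K$ and $K'$ be non-archimedean fields of characteristic $0$ and residue characteristic $p$ which contain all $p$-power roots of unity. If $\dim K\geqslant2$ and $\Pi_K\simeq\Pi_{K'}$, then $K$ and $K'$ are isomorphic as valued fields.*

*Proof.* Two characters with values in $\mathbb Z/p^n$ have zero cup product if and only if they lift to a homomorphism into the group of upper unitriangular $3\times3$ matrices over $\mathbb Z/p^n$. This group has class 2. So the given isomorphism induces an isomorphism $\kappa:\widehat{K'^*}\to\widehat{K^*}$ which preserves the vanishing of symbols modulo each $p^n$ in both directions.

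By Lemma 1.1 c), $\partial\varepsilon=0$ and $V=\bar V$. Put $\omega=\partial\circ\kappa:K'^*\to V$. By (1) and Corollary 2.3, applied to $\partial$, the homomorphism $\omega$ is $C$-Steinberg. As in Proposition 5.3, for each $a\in K\setminus\{0,1\}$ there are $x_n,y_n\in K'^*$ such that
$$\{x_n,y_n\}\in p^nK_2(K'),\qquad\omega(x_n)\to\partial a,\qquad\omega(y_n)\to\frac a{a-1}\,\partial a.\tag{6}$$

Suppose $\omega$ is degenerate with respect to $\ell$. Corollary 2.3, applied to $V/\ell$, shows that every $a$ with $\partial a\notin\ell$ lies in $\mathbb Q_p$. By Lemma 1.1 d) such elements generate $K^*$, which is absurd. So Proposition 2.1 gives a place $\iota:K'\to C\cup\{\infty\}$. The values of $\omega$ are $\Gamma_K$-invariant, so by uniqueness the finite values of $\iota$ lie in $C^{\Gamma_K}=K$.

Fix a regular element $t\in K'$. Since $\omega$ is bounded, there is an $m$ such that
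$$w_K(\omega(1-z))>w_K(\omega(t))\quad\text{for all }z\in p^mO_{K'}\cup p^mtO_{K'}.$$
For a non-zero $x\in O_{K'}$, one of the elements $z=p^mx$ and $z=p^mtx$ satisfies $w_K(\omega(z))\leqslant w_K(\omega(t))$. For this $z$, the relation (2) gives $\iota(z)\in m_K$. Thus $\iota(O_{K'})$ is a bounded subring of $K$, and so it lies in $O_K$. It follows that $\iota$ is an embedding of valued fields.

Its image $B$ is complete, and $\omega$ is $B$-Steinberg by (2). By (6) and Corollary 2.3, $B$ contains all $a\in K^*$ with $\partial a\ne0$. Hence $B=K$. The theorem is proved.
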